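\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{definition*}{Definition}
\newtheorem*{conjecture*}{Conjecture}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\T{\mathcal{T}}
\def\inn{\mathrm{in}}

\begin{document}

\title[Motions with constant moment of inertia]{Motions with constant moment of inertia in the planar four-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Saari conjectured that a solution of the $n$-body problem with constant moment of inertia must be a relative equilibrium. This is known for three bodies and, in the plane, for four equal masses. We prove it for the planar four-body problem for all positive masses outside a proper algebraic subset. The proof uses Puiseux series and needs no computer calculations.
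\end{abstract}

\maketitle

\section{Introduction}
Along a {\em relative equilibrium} of the $n$-body problem every mutual distance is constant, and therefore so is the moment of inertia $I$ about the center of mass. In 1970 Saari proposed the converse \cite{Saa}.

\begin{conjecture*}
Every solution of the Newtonian $n$-body problem with constant moment of inertia is a relative equilibrium.
\end{conjecture*}

McCord proved this for three equal masses in the plane \cite{McC}, and Moeckel for any three masses in any dimension \cite{Moe1,Moe2}. It also holds for collinear motions \cite{DPS} and for generic potentials \cite{SS}, and Zhou has proved a version for the restricted problem \cite{Zh}. It fails for five bodies if one mass may be negative \cite{Rob}. General proofs have been claimed, for instance in arXiv:2212.09718, but to our knowledge none has been accepted. For four bodies the best result we know is very recent and uses computer algebra.

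\begin{theorem*}[Mitra and Cao \cite{MC}]
Saari's conjecture holds for four equal masses in the plane.
\end{theorem*}

Our aim is to treat almost all choices of the four masses.

\begin{theorem}\label{th_main}
There is a nonzero polynomial $\Pi(m_1,m_2,m_3,m_4)$ with integer coefficients such that, for positive masses with $\Pi\ne0$, every solution of the planar four-body problem with constant moment of inertia is a relative equilibrium. In particular, Saari's conjecture holds for an open, dense set of masses of full measure.
\end{theorem}

We do not compute $\Pi$, and we prove nothing about the masses on which it vanishes. In particular Theorem~\ref{th_main} does not contain the equal-mass case.

The method comes from Moeckel's work on partially rigid motions \cite{Moe3}, which builds on \cite{HM,Moe1}. A constraint and all of its time derivatives define an algebraic variety. If a distance varies on this variety, the equations have a Puiseux series solution, whose exponents are controlled by Newton polytopes. For four bodies we cannot write these polytopes down. We use only the fact that the possible exponents form a polyhedral set. The flow lets us move within this set, and at an extremal exponent the bodies separate into two rigidly rotating groups. This forces a relation between the energy, the angular momentum and the masses. For generic masses the relation determines the two groups, and the theorem follows.

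We compare sizes in isotropic coordinates as Albouy and Kaloshin do for central configurations \cite{AK}. The algebraic closure of an orbit, fast-time limits and a third-order equation for a binary also appear in \cite{MC}. The relations we find are complex analogues of the critical values at infinity of \cite{Alb}.

\section{The planar four-body problem in isotropic coordinates}
Put the center of mass at the origin. For the position $(x_j,y_j)$ let $z_j=x_j+iy_j$ and $w_j=x_j-iy_j$, and regard these as independent complex variables. The letters $e,f,g$ denote pairs of bodies. For $e=ij$ put
$$z_e=z_i-z_j,\qquad w_e=w_i-w_j,\qquad r_e^2=z_ew_e\neq0,\qquad U_e=m_im_j/r_e.$$
Newton's equations are
\begin{equation}\label{eq_newton}
\ddot z_j=-\sum_{k\ne j}\frac{m_kz_{jk}}{r_{jk}^3},\qquad \ddot w_j=-\sum_{k\ne j}\frac{m_kw_{jk}}{r_{jk}^3}.
\end{equation}
Let $U=\sum U_e$ and
$$I=\sum m_jz_jw_j,\qquad K=\tfrac12\sum m_j\dot z_j\dot w_j,\qquad \Omega=\sum m_j(\dot z_jw_j-z_j\dot w_j).$$
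Both $K-U$ and $\Omega$ are conserved, and $\Omega=2i\omega$ where $\omega$ is the angular momentum. Recall that $I$ is a positive linear combination of the $r_e^2$.

A {\em splitting} divides the bodies into two groups, of sizes $2+2$ or $3+1$. A pair is {\em inner} if it lies in one group and is a {\em cross} pair otherwise. Let $(\xi_0,\eta_0)$ be the difference of the centers of mass of the groups. Then $I=I_\inn+I_0$ with $I_0=\mu_0\xi_0\eta_0$, and $K,\Omega$ decompose in the same way. Also $U=U_\inn+W$, where $W$ is the sum over cross pairs.

For a Jacobi vector $(\xi,\eta)$ write $D=\xi\partial_\xi+\eta\partial_\eta$ and $P=\dot\xi\partial_\xi+\dot\eta\partial_\eta$. Direct differentiation gives
\begin{equation}\label{eq_outer}
\ddot I_0=4K_0+2D_0W,\qquad \dot K_0=P_0W,\qquad \Omega_0^2=\dot I_0^2-8K_0I_0.
\end{equation}
Now take $(z_g,w_g)$, $g=ij$, as a Jacobi vector, with reduced mass $\mu_g$. Put $I_g=\mu_gr_g^2$ and $\sigma_g^2=-(m_i+m_j)/r_g^3$. If $W$ contains all terms of $U-U_g$ which depend on this vector, then
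\begin{equation}\label{eq_binary}
2\dot U_g=\sigma_g^2\dot I_g,\qquad \dddot I_g=\sigma_g^2\dot I_g+4P_gW+2\tfrac{d}{dt}(D_gW).
\end{equation}

{\em From now on the masses are positive and algebraically independent over $\Q$.} This assumption is removed in the proof of Theorem~\ref{th_main}. We need two consequences of it. The first concerns three bodies, for which we write (\ref{eq_newton}) as $\ddot z=-Az$, $\ddot w=-Aw$. The matrix $A$ acts on the plane $\sum m_jx_j=0$.

\begin{lemma}\label{lem_three}
Suppose a complex three-body configuration has $Az=\lambda z$ and $Aw=\lambda'w$.

(a) If $\lambda=\lambda'$, then $U^2I$ is algebraic over $\Q(m_1,m_2,m_3)$ but not over the field generated by two of the masses. In particular $U\ne0$.

(b) If $\lambda\ne\lambda'$, then $U=0$, $\lambda\lambda'\ne0$, and $\lambda/\lambda'$ is transcendental.
\end{lemma}
\begin{proof}
We have $U=\lambda I=\lambda'I$. The matrix $A$ is scalar exactly when the three $r_{ij}^3$ are equal.

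(a) If $A$ is scalar, then $U^2I=(\sum\zeta_{ij}m_im_j)^3/(m_1+m_2+m_3)$ with $\zeta_{ij}^3=1$, and the claim is clear. Otherwise $z$ and $w$ are proportional, so we may take $z=w=x$ and $r_{ij}=\pm x_{ij}$. The equations become $Bm=\lambda x$, where $B_{jk}=x_{jk}/r_{jk}^3$. This matrix is antisymmetric, with kernel spanned by $\kappa=(B_{23},B_{31},B_{12})$. If $\lambda=0$, both mass ratios are functions of $x_{12}/x_{13}$, which is impossible. So we scale to $\lambda=1$, and then $U^2I=U^3$.

The function $U+\frac12\sum m_jx_j^2$ is stationary in $x$, with value $\frac32U$. Hence every derivation $\partial$ of $\C$ satisfies
$$\tfrac32\,\partial U=\sum_j\Big(\tfrac12x_j^2+\sum_{k\ne j}\frac{m_k}{r_{jk}}\Big)\partial m_j.$$
It follows that $U$ is algebraic over the masses. If it were algebraic over $\Q(m_1,m_2)$, we would have
\begin{equation}\label{eq_m3}
\tfrac12x_3^2+m_1/r_{13}+m_2/r_{23}=0.
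\end{equation}
Now $\kappa\cdot x=0$. Also $\sum\kappa_j\ne0$, since otherwise these two equations would make the $r_{ij}^3$ equal. So $x_3\in\Q(x_{12},x_{13})$. The equation $Bm=x$ determines $m$ up to a multiple of $\kappa$. Equation (\ref{eq_m3}) determines this multiple, because
$$\frac{\kappa_1}{r_{13}}+\frac{\kappa_2}{r_{23}}=\frac{x_{21}}{x_{23}x_{31}r_{13}r_{23}}\neq0.$$
Thus all three masses lie in $\Q(x_{12},x_{13})$, a contradiction.

(b) Here $I=U=0$. Write $r_1=r_{23}$, $r_2=r_{13}$, $r_3=r_{12}$. These two equations are linear in the $1/m_k$, and are independent since $A$ is not scalar. Up to a common factor they give $m_3=r_1r_2/(r_1^3-r_2^3)$ and its cyclic permutations. So $r_1/r_3$ and $r_2/r_3$ are algebraically independent. Substitute these masses into
$$\operatorname{tr}A=\sum\frac{m_i+m_j}{r_k^3},\qquad \det A=(m_1+m_2+m_3)\sum\frac{m_k}{r_i^3r_j^3}.$$
Then $(\operatorname{tr}A)^2/\det A$ is a rational function of the two ratios. It tends to $4$ as $r_1\to r_2$ and to $\infty$ as $r_3\to0$. So it is not constant, and its value is transcendental.
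\end{proof}

\begin{definition*}
A {\em critical value} of a $3+1$ splitting is a number which is algebraic over the field generated by the masses of the triple, but not over the field generated by two of them. A critical value of a $2+2$ splitting with inner pairs $f,g$ is a number
$$(C_f+\alpha C_g)(C_f+\beta C_g)^2,\qquad C_{ij}=m_im_j/(m_i+m_j)^{1/3},$$
where $\alpha,\beta$ are nonzero algebraic numbers.
\end{definition*}
The order of $f,g$ affects only a nonzero algebraic factor, and we allow such a factor in the definition.

\begin{lemma}\label{lem_values}
Different splittings have no critical value in common.
\end{lemma}
\begin{proof}
A number algebraic over two different triples of masses is algebraic over the two masses they share. A critical value of a $2+2$ splitting is not algebraic over any three masses. Finally, suppose the splittings $12|34$ and $13|24$ share a value. By algebraic independence, the resulting identity holds for all positive masses. Letting $m_4\to0$ makes $C_{12}^3/C_{13}^3$ constant, which is false.
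\end{proof}

\section{Solutions with constant moment of inertia}
Let $\gamma(t)$ be a real solution with $I$ constant. The identity $\ddot I=4K-2U$ and conservation of energy show that $U=2K$ is a positive constant $U^\circ$. Let $V$ be the Zariski closure of $\gamma$ in the complex variety with coordinates $z_j,w_j,\dot z_j,\dot w_j,r_e^{\pm1}$. Since $\gamma$ is analytic, $V$ is irreducible. It is invariant under (\ref{eq_newton}), and $I,U,K,\Omega$ are constant on it. We may renumber the bodies or interchange $z$ and $w$ at any stage, since this changes only the sign of $\omega$.

A {\em point} will mean a point of $V$ whose coordinates are formal Puiseux series in a parameter $s$. A series with lowest term $cs^n$ has {\em size} $|\cdot|=2^{-n}$, and logarithms are taken to base $2$. A point is {\em split} if there is a splitting such that
\begin{itemize}
\item $|r_g|=1$ for inner pairs and $|r_g|>1$ for cross pairs, and
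\item $U^\circ\omega^2$ is a critical value of the splitting.
\end{itemize}

\begin{proposition*}
If a distance $r_*$ is not constant on $V$, there is a split point with $|r_*|>1$.
\end{proposition*}

\begin{proof}[Proof of Theorem~\ref{th_main}]
Suppose $\gamma$ is not a relative equilibrium. By the proposition there is a split point, and by Lemma~\ref{lem_values} all split points have the same splitting. Its inner distances have size $1$ at every split point, so by the proposition they are constant on $V$. Then $W=U^\circ-U_\inn$ is constant on $V$. At a split point $|W|<1$, so this constant is zero. But $W>0$ along $\gamma$. This proves the conjecture for algebraically independent masses.

Now regard the masses as variables. By the Hilbert basis theorem, constancy of $I$, or of a distance, along a solution is equivalent to the vanishing of finitely many time derivatives at the initial condition. By the Tarski--Seidenberg theorem, the masses admitting a counterexample form a semialgebraic set defined over $\Q$. It contains no point with algebraically independent coordinates, so it has empty interior. Hence it lies in the zero set of a nonzero integer polynomial.
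\end{proof}

The rest of the paper proves the proposition. We use the following standard result; see \cite{BJSST} and \cite[Sections 2.6 and 3.2]{MS}.

\begin{theorem*}
Let $Y$ be a closed subvariety of $(\C^*)^n$. There are finitely many polynomials vanishing on $Y$ with the following property. A vector $u\in\Q^n$ is the vector of logarithmic sizes of a Puiseux point of $Y$ if and only if, on the Newton polytope of each of these polynomials, the linear function $u$ attains its maximum at more than one vertex.
\end{theorem*}

For a point of $V$ put $N=\max(1,|\dot z_e/z_e|,|\dot w_e/w_e|)$, the maximum being over all pairs. The {\em exponent vector} of the point consists of all $\log|z_e|$, all $\log|w_e|$, and $\log N$. Divide $V$ into pieces according to which of the $\dot z_e,\dot w_e$ vanish, and apply the theorem to each piece. We find that the exponent vectors are exactly the rational vectors of a finite union $\T$ of closed rational polyhedral cones. The same holds if we also record the size of one more function, at the points where it is nonzero. All minimization problems below are rational and piecewise linear on $\T$ and are bounded below, so they have rational solutions.

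\subsection*{Leading terms and moves}
Let $e,f$ be equal or {\em adjacent}, that is, have one body in common. We call
$$\frac{z_e}{r_e^3z_f}\qquad\text{and}\qquad\frac{w_e}{r_e^3w_f}$$
the {\em ratios} of $e$ on $z_f$ and on $w_f$. Up to nonzero constants they are the terms of $\ddot z_f/z_f$ and $\ddot w_f/w_f$. Let $\phi$ be the largest size of a ratio and let $a=\max|r_e|^{-3}$. Since $U=U^\circ\ne0$, we have $\phi\ge a\ge1$. For the same reason, a pair which is strictly shorter than all others has $|r_e|=1$. Note that no ratio grows when the $|z_e|$ and $|w_e|$ are increased.

Call $\rho\in2^\Q$ an {\em admissible rate} at a point if $|x^{(k)}|\le\rho^k|x|$ for all $k$ and for each $x$ among the $z_e,w_e$. By induction on $k$, every $\rho\ge\max(N,\phi^{1/2})$ is admissible.

Given an admissible rate, put $\tau=s^{-\log\rho}t$. The formal solution of (\ref{eq_newton}) through the point lies in $V$. It is a Laurent series in a root of $s$ with coefficients in $\C[[\tau]]$. For a function $F$, let $\|F\|$ be the size of this series and $\bar F(\tau)$ its {\em leading term}, the coefficient of the lowest power of $s$. Then $\|x\|=|x|$ for $x=z_e,w_e,r_e$, and $\|\dot F\|\le\rho\|F\|$ for all $F$. We write $F=O(c)$ for $\|F\|\le c$ and $F=o(c)$ for $\|F\|<c$.

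Primes denote $\tau$-derivatives. The leading terms satisfy Newton's equations with all ratios of size less than $\rho^2$ deleted. If no ratio on $x$ remains, $\bar x$ is {\em linear}, by which we mean a polynomial of degree at most one.

\begin{lemma}\label{lem_move}
Let $|\cdot|_v$ be a nonarchimedean absolute value on $\C((\tau))$, trivial on $\C$, with nonzero values in $2^\Q$. For small rational $\delta>0$ there is a point at which each $x=z_e,w_e$ has size $|x|\,|\bar x|_v^\delta$. At this point $\dot x/x$ has size $\rho|\bar x'/\bar x|_v^\delta$ if $\bar x'\neq0$, and size less than $\rho$ otherwise.
\end{lemma}
\begin{proof}
The pair $(\|F\|,|\bar F|_v)$, ordered lexicographically, is a valuation. The formal solution lies in one piece of $V$. So in each of the finitely many polynomials attached to this piece, the largest value is taken by at least two monomials. For small $\delta$ these monomials also maximize $\|F\|\,|\bar F|_v^\delta$. Now apply the theorem above.
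\end{proof}

We call this a {\em move}. Absolute values extend from subfields, so the following moves are available. If $F$ is transcendental over $k=\C$ or $k=\C(\tau)$, we can let $F\to\infty$ {\em over $k$}, choosing $v$ trivial on $k$ with $|F|_v>1$. If the relevant leading terms are algebraic over $\C(\tau)$, we can let $\tau\to\infty$ on any branch, and $\log|\cdot|_v$ is the order of growth in $\tau$.

The critical values will come from the next lemma.

\begin{lemma}\label{lem_rigid}
Suppose that for some splitting $W$ and $D_0W$ are $o(1)$, and the inner distances have size $1$ with $\dot r_g,\ddot r_g=o(1)$. Then $2K_\inn=U^\circ+o(1)$ and $\Omega_\inn=2i\omega+o(1)$. If also $\dot w_g/w_g=q+o(1)$ for all inner $g$, with $q=O(1)$, then $U^\circ\omega^2=U_\inn^2I_\inn+o(1)$.
\end{lemma}
\begin{proof}
Since $I$ is constant, $I_0=O(1)$ and $\dot I_0,\ddot I_0=o(1)$. By (\ref{eq_outer}), $K_0$ and $\Omega_0$ are $o(1)$. In the second case $\dot z_g/z_g=-q+o(1)$. So $U^\circ=-q^2I_\inn$ and $i\omega=-qI_\inn$, up to $o(1)$.
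\end{proof}

\subsection*{Corners}
Put $|z|=\max|z_e|$, $|w|=\max|w_e|$ and $R^2=|z||w|$. Two nontrivial partitions of a set always separate a common pair, so $R=\max|r_e|$. A pair is {\em long} if $|r_e|=R$, and a point is {\em at infinity} if $R>1$.

Adjacent pairs $e,f$ form a {\em corner} if $|z_f|<|z_e|$ and $|w_e|<|w_f|$. The third side of their triangle is then longer than both. The ratio of $e$ on $z_f$ and the ratio of $f$ on $w_e$ are the {\em corner ratios}. Their sizes exceed $|r_e|^{-3}$ and $|r_f|^{-3}$, respectively.

Every other ratio has size at most $a$, with equality only for a ratio of a shortest pair. Indeed, if $|z_e|\le|z_f|$, the ratio of $e$ on $z_f$ has size at most $|r_e|^{-3}$. If $|z_f|<|z_e|$ and $|w_f|\le|w_e|$, its size is at most $|r_er_f^2|^{-1}<|r_f|^{-3}$.

\begin{lemma}\label{lem_corners}
Suppose a point at infinity has a corner. Up to renumbering and interchanging $z,w$, the corners are the $(e,f)$ with $f\in F$, in one of the following cases.
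\begin{itemize}
\item[(A)] $F=\{f\}$, and all other pairs are longer than $e$ and $f$.
\item[(B)] $e=13$ and $F=\{12,34\}$, with the splitting $12|34$.
\item[(C)] $e=14$ and $F=\{12,13\}$, with the splitting $123|4$.
\end{itemize}
In (B) and (C), inner pairs have $|z_g|<|z|$ and $|w_g|=|w|$, cross pairs have $|z_g|=|z|$, and cross pairs other than $e$ are long.
\end{lemma}
\begin{proof}
Let $\hat z_j,\hat w_j\in\C$ be the coefficients of $z_j,w_j$ at the sizes $|z|,|w|$. Since $I$ is constant and $R>1$, $\sum m_j\hat z_j\hat w_j=0$. A corner $(e,f)$ requires $\hat z_f=\hat w_e=0$. If $\hat z$ and $\hat w$ each take at least three values, we have (A).

Otherwise assume $\hat z$ takes two values. This defines a splitting, and $\sum m_j\hat w_j=0$ within each group. If all cross pairs have $\hat w_g\ne0$, they are long. Then the corner lies in a triple, and we have (A). So suppose $\hat w_e=0$ for a cross pair.

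For the splitting $123|4$ we get $\hat w_1=\hat w_4=0$ and $m_2\hat w_2=-m_3\hat w_3\ne0$, which is (C). For $12|34$ we get $\hat w_1=\hat w_3\ne0$, $\hat w_2=-m_1\hat w_1/m_2$ and $\hat w_4=-m_3\hat w_1/m_4$. Since $m_1m_4\ne m_2m_3$, this is (B).
\end{proof}

In cases (B) and (C), respectively, the definition of $\eta_0$ gives
\begin{equation}\label{eq_cm}
\frac{m_2w_{12}}{m_1+m_2}-\frac{m_4w_{34}}{m_3+m_4}=w_e-\eta_0,\qquad
\frac{m_2w_{12}+m_3w_{13}}{m_1+m_2+m_3}=w_e-\eta_0.
\end{equation}
Here $\mu_0\xi_0\eta_0=I-I_\inn=o(R^2)$, so the right-hand sides are $o(|w|)$. Thus the leading terms $\bar w_g$ of the inner pairs are constant multiples of one another.

\section{Reduction to settled points}
Call a point at infinity {\em settled} if $N^2\le\phi=a$.

\begin{lemma}\label{lem_settle}
For every point at infinity there is a point, either settled or split, at which each $z_e$ and each $w_e$ is at least as large.
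\end{lemma}
\begin{proof}
Among the points satisfying these inequalities, minimize $\phi$ and then $N$. Call a move {\em expanding} if $|\bar x|_v\ge1$ for all $x=z_e,w_e$. An expanding move increases no ratio, so it can lower neither $\phi$ nor $N$. We assume the point is not settled and show that it is split.

\smallskip
{\em Step 1: the limiting equations.} If $N^2>\phi$, all the $\bar z_e,\bar w_e$ are linear at the rate $\rho=N$. Then $\tau\to\infty$ is expanding and lowers $N$. So $N^2\le\phi$ and $\phi>a$, and Lemma~\ref{lem_corners} applies.

Write $\xi=z_e$ and $y=w_e$. Let $b=\min_{f\in F}|r_f|$, and let $F_0$ be the set of $f\in F$ attaining this minimum. The largest corner ratios of the two kinds belong to $F_0$ and have sizes
$$S=\frac{|z_ew_f|}{|r_e|^3b^2},\qquad T=\frac{|z_ew_f|}{|r_e|^2b^3},\qquad \phi=\max(S,T).$$
At the rate $\rho=\phi^{1/2}$ we get
\begin{equation}\label{eq_corner}
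\bar z_f''=c_f(\bar\xi\bar y^3)^{-1/2}\quad(f\in F_0),\qquad \bar y''=\sum_{f\in F_0}d_f(\bar w_f\bar z_f^3)^{-1/2}.
\end{equation}
The constants $c_f$ are nonzero exactly when $S=\phi$, and the $d_f$ exactly when $T=\phi$. All other $\bar z_g,\bar w_g$ are linear. If $F_0=\{f,f'\}$ and $S=\phi$, then $\bar z_{f'}$ is a nonzero multiple of $\bar z_f$ plus a linear function.

\smallskip
{\em Step 2: the case $S=T$.} Here $|r_e|=b$. We claim that the coefficient of $U_e+\sum_{F_0}U_f$ at size $1/b$ is algebraic over $\C(\tau)$. If no pair is shorter than $b$, this follows from $U=U^\circ$. The only other pair which can contribute is $23$ in case (C), and $\bar z_{23},\bar w_{23}$ are linear.

Otherwise we are in case (C) and $23$ is the only shortest pair. Then $|r_{23}|=1$ and $\bar r_{23}$ is constant. Apply (\ref{eq_binary}) with $g=23$ and $W=U-U_{23}$. For $f$ adjacent to $g$ we have $|z_g|\le|z_f|$ and $|w_g|\le|w_f|$. So $D_gW=O(1/b)$ and $P_gW=O(\rho/b)$. Since $\dot I_g=-2\dot W/\sigma_g^2$, we get $(\dot W/\sigma_g^2)\,\ddot{}=O(\rho/b)$. As $\rho>1$, the coefficient of $W$ at size $1/b$ has third derivative zero. This proves the claim.

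Suppose the $\bar z_f$, $f\in F_0$, are transcendental over $\C(\tau)$, and let them tend to $\infty$ over $\C(\tau)$. By the claim $(\bar\xi\bar y)^{-1/2}$ stays bounded, so $|\bar y|_v\ge1$. The move is expanding and lowers both $S$ and $T$, a contradiction.

So the $\bar z_f$ are algebraic, and by (\ref{eq_corner}) so is $\bar y$. Let $\tau\to\infty$. Let $n_f,n,\alpha,\beta$ be the orders of growth of $\bar z_f,\bar y,\bar w_f,\bar\xi$, so that $\alpha,\beta\in\{0,1\}$. The first equation of (\ref{eq_corner}) gives
$$n_f\ge2-\tfrac12(\beta+3n),\qquad\text{with equality unless }n_f\in\{0,1\}.$$
If $n<0$, equality holds for all $f\in F_0$. The second equation then gives $n-2\le-\frac32n_f$, that is, $5n\ge4-3\beta$. This is a contradiction.

If some $n_f<0$, equality holds for this $f$ and $n>1$. A second element $f'$ of $F_0$ either has $n_{f'}\ge0$ or has $\bar z_{f'}$ proportional to $\bar z_f$. In either case $\bar y''\ne0$ implies $n-2=-\frac12(\alpha+3n_f)$. Then $5n_f=4-3\alpha+2\beta>0$, again a contradiction.

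Thus the move is expanding. It lowers $S$, because $\bar z_f''/\bar z_f\to0$. It lowers $T$ unless $\alpha=n_f=n=0$ for some $f$, which the displayed inequality excludes. Hence $S\ne T$.

\smallskip
{\em Step 3: the case $S\neq T$.} Suppose first that $T>S$ and $F_0=\{f,f'\}$. We claim that the linear functions $\bar z_f,\bar z_{f'}$ are proportional. If not, the inner pairs are exactly the shortest pairs, and their $\bar z_g$ are pairwise nonproportional. Then $U=U^\circ$ says that $\bar w_f^{-1/2}$ times a combination of the $\bar z_g^{-1/2}$, with nonzero coefficients, is constant. This fails near a root of one of the $\bar z_g$.

So, whichever of $S,T$ is larger, each function $X$ in (\ref{eq_corner}) which is acted on by a ratio of size $\phi$ satisfies
$$X''=c(\ell_1\ell_2^3)^{-1/2}$$
with $\ell_1,\ell_2$ linear. Suppose $c\ne0$. If $X$ is transcendental over $\C(\tau)$, let $X\to\infty$ over $\C(\tau)$. If it is algebraic, let $\tau\to\infty$. Then $X''$ has order at least $-2$, so $X$ has order at least $0$, and $X''/X\to0$. In both cases an expanding move lowers $\phi$.

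Therefore $c=0$. This means that $T>S$, that $F_0$ has two elements, and that the two terms of $\bar y''$ cancel. All leading terms are now linear. They are constant, since otherwise $\tau\to\infty$ would lower $N$. So $N^2<T$.

By (\ref{eq_cm}), the cancellation fixes the ratios of the inner distances to leading order. In case (B) it says that $\sigma_{12}^2$ and $\sigma_{34}^2$ have the same leading term. To leading order this gives
\begin{equation}\label{eq_valB}
U_\inn^2I_\inn=(C_{12}+\zeta C_{34})^3,\qquad \zeta^3=1.
\end{equation}
In case (C) it says $r_{13}/r_{12}=\zeta$ with $\zeta^3=1$. Then $w_{13}/w_{12}=-m_2/m_3$ and $z_{13}/z_{12}=-\zeta^2m_3/m_2$. So $r_{23}/r_{12}=\chi$, where $\chi^2=(1+m_2/m_3)(1+\zeta^2m_3/m_2)\ne0$. To leading order,
\begin{equation}\label{eq_valC}
U_\inn^2I_\inn=(m_2+\zeta^2m_3)\big(m_1(m_2+\zeta^2m_3)+m_2m_3/\chi\big)^2.
\end{equation}
This is a quadratic polynomial in $m_1$ with leading coefficient $(m_2+\zeta^2m_3)^3$.

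So (\ref{eq_valB}) and (\ref{eq_valC}) are critical values of their splittings. They are nonzero, so the leading terms of $U_\inn$ and $I_\inn$ do not cancel. The inner pairs are the shortest, so $U=U^\circ$ gives $b=1<|r_e|$. It remains to verify the hypotheses of Lemma~\ref{lem_rigid}, and for this we need a slower rate.

\smallskip
{\em Step 4: a slower rate.} Now $a=1$, $T=|w|/|y|$ and $|r_e|^{-1}=S/T$. Let $\nu$ be the largest size of $\dot z_g/z_g$ or $\dot w_g/w_g$ for inner $g$. Put $\Lambda=\max(1,S,\nu^2)<T$ and
$$\rho=\max\big((T\Lambda)^{1/4},\ |\dot\xi/\xi|,\ |\dot y/y|,\ |\ddot y/y|^{1/2},\ |\dddot y/y|^{1/3}\big),$$
so that $\rho^2>\Lambda$.

This rate is admissible. We prove the bounds by induction on $k$, together with $|x^{(k)}|\le\Lambda\rho^{k-2}|x|$ for inner coordinates $x$ and $k\ge2$. The first derivatives are bounded by definition, since a cross coordinate differs from $\pm\xi$ or $\pm y$ by inner ones. Every ratio on a coordinate other than $y$ has size at most $\Lambda$, which gives the inductive step for those coordinates. Finally, $\ddot y$ is the sum of $G$ and of monomials of size at most $|y|$, where $G$ consists of two monomials of size $T|y|$ in the inner coordinates. For $k\ge2$ the inductive hypothesis gives
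$$|G^{(k)}|\le T|y|\Lambda\rho^{k-2}\le\rho^{k+2}|y|,$$
which bounds $y^{(k+2)}$.

At this rate the inner coordinates have constant leading terms, and $\bar\xi$ is linear. The coefficients of the inner $\dot x/x$ at size $\Lambda^{1/2}$ are also constant. In $\ddot G$, the only factor with a nonconstant leading term which can contribute is therefore the ratio of $e$ on $z_f$. Hence
$$\bar y''''=c_0+c_1(\bar\xi\bar y^3)^{-1/2}$$
for some constants $c_0,c_1$.

We claim that $\bar y$ is constant. If it is transcendental over $\C(\tau)$, letting $\bar y\to\infty$ over $\C(\tau)$ is expanding and lowers $T$. If it is algebraic, the equation excludes a pole at any finite $\tau$. So a nonconstant $\bar y$ has a pole on some branch at $\tau=\infty$, and this move also lowers $T$. The claim follows.

If $\rho^4>T\Lambda$, then $\rho=|\dot\xi/\xi|=N$ and $\tau\to\infty$ lowers $N$. So $\rho^4=T\Lambda$. Put $\epsilon=\rho^2/T=(\Lambda/T)^{1/2}<1$.

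Since $\ddot y=o(\rho^2|y|)$, we have $G=o(\epsilon|w|)$. Also $\eta_0=O(1/|z|)=O(|y|)$. So by (\ref{eq_cm}) the quotients of the inner $w_g$ are constant up to $O(1/T)=o(\epsilon)$. The calculation of Step 3 now shows that the quotients of the inner distances are constant up to $o(\epsilon)$. Since $W=O(S/T)=o(\epsilon)$ and $U=U^\circ$, the inner distances themselves are constant up to $o(\epsilon)$. We have $\rho\epsilon<\Lambda^{1/2}$, $\rho^2\epsilon=\Lambda$ and $\rho<T$. Differentiating gives
$$\dot r_g=o(\Lambda^{1/2}),\qquad \ddot r_g=o(\Lambda),\qquad \dot w_g/w_g=q+o(1),\qquad \dot z_g/z_g=-q+o(\Lambda^{1/2})$$
for all inner $g$, with a common $q=O(\Lambda^{1/2})$. Moreover $D_0W=O(1/|r_e|)=o(1)$.

By (\ref{eq_outer}), $K_0=o(\Lambda)$, and so $-q^2I_\inn=U^\circ+o(\Lambda)$. Suppose $\Lambda>1$. Then $q^2=o(\Lambda)$, and so $\nu^2<\Lambda$. Differentiating $r_f^2=z_fw_f$ twice gives $\ddot z_f/z_f=o(\Lambda)$. But $\ddot z_f/z_f$ is one term of size $S$ plus $O(1)$, so $S<\Lambda$. This contradicts the definition of $\Lambda$. Thus $\Lambda=1$, Lemma~\ref{lem_rigid} applies, and the point is split.
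\end{proof}

At a settled point, no shortest pair $g$ belongs to a corner. Hence $|z_g|\le|z_f|$ and $|w_g|\le|w_f|$ for all $f$ adjacent to $g$. In particular, if two adjacent pairs are shortest, so is the third side of their triangle. Since $R>1$, the shortest pairs form
$$\text{a single pair,}\qquad\text{two disjoint pairs,}\qquad\text{or a triangle.}$$
In the last two cases they are the inner pairs of a splitting. The same inequalities show that every cross pair has $|z_f|=|z|$ and $|w_f|=|w|$. There are no corners, and all ratios of cross pairs have size less than $a$.

We use the rate $\rho=a^{1/2}$ at such points. The inner leading terms of each group solve Newton's equations for that group alone. The coefficients of $\xi_0,\eta_0$ at the sizes $|z|,|w|$ are linear. Also $\|\xi_0\eta_0\|\le1$, and $W,D_0W=O(1/R)$.

\section{Binaries}
\begin{lemma}\label{lem_two}
Consider a settled point whose shortest pairs are two disjoint pairs. Their distances have constant leading terms. If $a>1$, the leading term of every cross distance is nonconstant. If $a=1$, the point is split, and the leading terms of the inner distances belong to a finite set which does not depend on the point.
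\end{lemma}
\begin{proof}
Let the pairs be $12$ and $34$, and index their quantities by $k=1,2$. Thus $(\xi_k,\eta_k)$ is the relative position, $M_k$ the sum of the masses and $p_k$ their product. In the Kepler problem $u_k=1/\bar r_k$ satisfies
$$u_k'^2=u_k^4(h_k+2M_ku_k+c_ku_k^2)$$
for some constants $h_k,c_k$. Also $p_1u_1+p_2u_2$ is constant, equal to $U^\circ$ if $a=1$ and to $0$ if $a>1$.

If $u_1$ varies, then $p_1^2u_1'^2=p_2^2u_2'^2$ is a polynomial identity in $u_1$. For $a=1$ it gives a nonzero polynomial of degree at most six with two roots of multiplicity at least four. For $a>1$ the terms of degree five give $M_1/p_1^3=-M_2/p_2^3$. Both are impossible, so the $\bar r_k$ are constant. It follows that
$$\bar\xi_k\propto\exp(\sigma_k\tau),\qquad \bar\eta_k\propto\exp(-\sigma_k\tau),\qquad \sigma_k^2=-M_k/\bar r_k^3\neq0.$$
Put $\sigma_0=0$.

Assume $\sigma_1\ne\sigma_2$, and let $\tau\to\infty$ on a ray where the three numbers $\operatorname{Re}\sigma_k\tau$ are distinct. For $m\in\{1,2\}$ and $n\in\{3,4\}$ we have $z_{mn}=\xi_0+\alpha_m\xi_1-\beta_n\xi_2$, and likewise for $w_{mn}$. Here
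$$(\alpha_1,\alpha_2)=(m_2,-m_1)/M_1,\qquad(\beta_3,\beta_4)=(m_4,-m_3)/M_2.$$
Along the ray, one $\xi_i$ dominates all four $\bar z_{mn}$, and one $\eta_j$ dominates all four $\bar w_{mn}$. Since $\|\xi_k\eta_k\|\le1<R^2$ for $k=0,1,2$, we have $i\ne j$. So each $1/\bar r_{mn}$ behaves like a power of $\tau$ times $\exp(\gamma\tau)$, where
$$\gamma=\tfrac12(\sigma_j-\sigma_i)\ne0.$$

If $\sigma_1=\sigma_2$, then $\bar r_1/\bar r_2$ is a positive multiple of a cube root of unity, and $p_1u_1+p_2u_2\ne0$. So $a>1$ implies $\sigma_1\ne\sigma_2$, and the claim for $a>1$ follows.

Now let $a=1$. We show that
\begin{equation}\label{eq_res}
\sigma_1/\sigma_2\in\{\pm1,\pm2,\pm\tfrac12\}.
\end{equation}
Assume $\sigma_1^2\ne\sigma_2^2$. First, the dominant terms of $\bar W$ on the ray do not cancel. If $\{i,j\}=\{0,1\}$, their sum is proportional to $\sum\pm m_mm_n\alpha_m^{-1/2}$, whose real part is a nonzero multiple of $m_3\pm m_4$. The case $\{0,2\}$ is symmetric. If $\{i,j\}=\{1,2\}$, the sum is proportional to $\sum\pm m_mm_n(\alpha_m\beta_n)^{-1/2}$. Its real part is a nonzero multiple of $(m_1m_3)^{3/2}\pm(m_2m_4)^{3/2}$. None of these numbers vanishes.

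Let $L_k=d^2/d\tau^2-\sigma_k^2$. By (\ref{eq_outer}) and (\ref{eq_binary}), the three functions $\dot I_k$ satisfy, to leading order,
$$L_k\dot I_k=G_k,\qquad G_k=4P_kW+2(D_kW)',\qquad \dot I_0+\dot I_1+\dot I_2=0.$$
The $G_k$ are $O(1/R)$. So are the $\dot I_k$, since otherwise their largest terms would give a linear relation between the kernels of $L_0,L_1,L_2$. Taking coefficients at size $1/R$ and applying $L_0L_1L_2$ to the last equation, we get
$$L_1L_2G_0+L_0L_2G_1+L_0L_1G_2=0.$$
Let $l$ be the index different from $i,j$. Along the ray,
$$G_i/\bar W\to-2\sigma_i-\gamma,\qquad G_j/\bar W\to2\sigma_j-\gamma,\qquad G_l/\bar W\to0,$$
and these asymptotics can be differentiated. Hence
\begin{align*}
0&=(\gamma^2-\sigma_l^2)\big[(\gamma^2-\sigma_j^2)(-2\sigma_i-\gamma)+(\gamma^2-\sigma_i^2)(2\sigma_j-\gamma)\big]\\
&=\tfrac32\gamma(\sigma_i+\sigma_j)^2(\gamma^2-\sigma_l^2).
\end{align*}
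So $\sigma_l=\pm\gamma$. Then $l\ne0$, one of $i,j$ is $0$, and (\ref{eq_res}) follows.

By (\ref{eq_res}), $\bar r_1/\bar r_2$ lies in a finite set. Since $p_1u_1+p_2u_2=U^\circ\ne0$, so do $\bar r_1$ and $\bar r_2$. Finally, Lemma~\ref{lem_rigid} gives $U^\circ=-\sigma_1^2\bar I_1-\sigma_2^2\bar I_2$ and $i\omega=\sigma_1\bar I_1+\sigma_2\bar I_2$, and so
$$U^\circ\omega^2=(\sigma_1^2\bar I_1+\sigma_2^2\bar I_2)(\sigma_1\bar I_1+\sigma_2\bar I_2)^2.$$
We have $\sigma_1^4\bar I_1^3=C_{12}^3$ and $\sigma_2^4\bar I_2^3=C_{34}^3$, and $\sigma_1/\sigma_2$ is rational. So this is a critical value of $12|34$.
\end{proof}

\begin{lemma}\label{lem_one}
No point has exactly one pair with $|r_g|\le1$.
\end{lemma}
\begin{proof}
Among such points choose one with the fewest ratios of size at least $1$. By Lemma~\ref{lem_settle} we may assume it is settled, so $\phi=N=1$. Use the rate $\rho=1$. Every ratio of size $1$ has a constant leading term, since otherwise a move would make it smaller and reduce the count.

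Let the shortest pair be $23$. Then $\bar r_{23}$ is constant, so $\bar w_{23}\propto E$ and $\bar z_{23}\propto1/E$, where $E=\exp(\sigma\tau)$ and $\sigma^2=\bar\sigma_{23}^2\ne0$.

\smallskip
{\em Step 1: all corner ratios have size less than $1$.} Suppose not. The shortest pair lies in no corner, so we are in case (C), with the numbering used there. Keep the notation $\xi,y,S,T,b$. Since $|z_{23}|<|z_{12}|$, the coordinates $z_{12},z_{13}$ have a common leading term $X$. By (\ref{eq_cm}), $\bar w_{12}$ and $\bar w_{13}$ are multiples of $E$ with negative quotient. So the leading term of $U_{12}+U_{13}$ is a nonzero multiple $u$ of $(XE)^{-1/2}$. The function $\bar\xi$ is linear.

If $S=1>T$, then $\bar y$ is linear. Constancy of the ratio gives $X\propto(\bar\xi\bar y^3)^{-1/2}$ and makes $X''/X$ a nonzero constant. No algebraic function has this property.

So $T=1$ and $|r_e|\ge b$. Apply (\ref{eq_binary}) to $g=23$ and $W=U-U_{23}$. At size $1/b$ we have $D_gW=-u/2$ and $P_gW=-\sigma u/2$. Eliminating $\dot I_g$ gives
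\begin{equation}\label{eq_forced}
\bar W'''-\sigma^2\bar W'=\sigma^3u+\tfrac12\sigma^2u'.
\end{equation}

If $S<1$, then $X$ is linear, $\bar y\propto(EX^3)^{-1/2}$, and $\bar y''/\bar y$ is constant. So $X$ has no root and is constant. Then $\bar W=u\propto E^{-1/2}$, and (\ref{eq_forced}) reads $\frac38=\frac34$.

If $S=1$, both $\bar\xi X^2\bar y^3$ and $EX^3\bar y^2$ are constant. Hence
$$X\propto E^{-3/5}\bar\xi^{2/5},\qquad \bar y\propto E^{2/5}\bar\xi^{-3/5}.$$
As $X''/X$ is constant, $\bar\xi$ is constant, and $u\propto E^{-1/5}$. Newton's equations give
$$\frac{\ddot z_{12}}{z_{12}}=-\frac{U_{14}}{m_1z_{12}y}+o(1),\qquad \frac{\ddot y}{y}=-\frac{U_{12}+U_{13}}{m_1z_{12}y}+o(1).$$
The left sides have leading terms $\frac9{25}\sigma^2$ and $\frac4{25}\sigma^2$. So $\bar U_{14}=\frac94u$ and $\bar W=\frac{13}4u$. Now (\ref{eq_forced}) reads $\frac{78}{125}=\frac9{10}$. This completes Step 1.

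\smallskip
{\em Step 2: a second binary appears.} Let $f$ range over the four pairs adjacent to $23$. We know that $|z_{23}|\le|z_f|$ and $|w_{23}|\le|w_f|$. One of these two inequalities is strict for all $f$. Otherwise, say, $|z_{12}|=|z_{13}|=|z_{23}|$ and $|w_{24}|=|w_{34}|=|w_{23}|$. Then $14$ is the only long pair, which is impossible because $I$ is constant. So assume $|z_{23}|<|z_f|$ for all $f$.

For $\lambda\ge0$ define a vector $u(\lambda)$ from the exponent vector of our point by the replacements
$$|w_{23}|\mapsto2^\lambda|w_{23}|,\qquad|z_{23}|\mapsto2^{-\lambda}|z_{23}|,\qquad|w_f|\mapsto\max(|w_f|,2^\lambda|w_{23}|).$$
The other entries are unchanged. For this vector, the ratio of $f$ on $z_{23}$ has size at most $1/|r_f|<1$. The remaining ratios of pairs other than $23$ have not increased, so they too are less than $1$. The ratios of $23$ on $z_f$ are less than $1$, and those on $w_f$ are at most $1$.

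Suppose $\lambda$ is rational and $u(\lambda)\in\T$. At a corresponding point we again have $\bar w_{23}\propto E$ and $\bar z_{23}\propto1/E$ for an exponential $E$. If $|w_f|=|w_{23}|$, then $\bar w_f$ is a linear function plus a nonzero multiple of $E$. All other leading terms are linear. So letting $E\to\infty$ over $\C(\tau)$ shows that $u(\lambda+\delta)\in\T$ for small $\delta$. The set of $\lambda$ with $u(\lambda)\in\T$ is a finite union of closed intervals with rational endpoints. Hence it is all of $[0,\infty)$.

As $\lambda\to\infty$, the vectors $u(\lambda)/\lambda\in\T$ converge to a rational vector $u_\infty$ with $|r_{23}|=|r_{14}|=1$, $|r_f|=\sqrt2$ and $\phi=N=1$. Lemma~\ref{lem_two} applies to every point with this exponent vector. So there is a fixed nonzero polynomial $Q$ with $|Q(r_{14})|<1$ at all such points.

On the other hand, points with exponent vector $u(\lambda)/\lambda$ have $|r_{14}|>1$. Therefore $|Q(r_{14})|=|r_{14}|^{\deg Q}$, which tends to $1$. Record $Q(r_{14})$ as an additional coordinate. The enlarged polyhedral set is closed, so some point with exponent vector $u_\infty$ has $|Q(r_{14})|=1$. This is a contradiction.
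\end{proof}

\section{Rigidity proof}
We first record a simple fact about a complex three-body solution whose distances have constant quotients. Its shape coordinates $z_{12}/z_{13}$ and $w_{12}/w_{13}$ are constant, because their product and the product of their differences from $1$ are constant. So
\begin{equation}\label{eq_shape}
z=\Phi(\tau)z^0,\qquad w=\Psi(\tau)w^0,
\end{equation}
and Newton's equations show that $z^0,w^0$ are eigenvectors of $A$. Thus Lemma~\ref{lem_three} applies.

\begin{lemma}\label{lem_triple}
A settled point with $a=1$ is split.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem_two} and \ref{lem_one}, we may assume the shortest pairs form a triangle. Suppose one of its sides has a nonconstant leading term, and let this term tend to $\infty$. After the move, this side and the three cross distances have size greater than $1$. This remains true after applying Lemma~\ref{lem_settle}. Only two adjacent pairs can now have $|r_g|\le1$. So the new point is not split, and it is settled with a single shortest pair. This contradicts Lemma~\ref{lem_one}.

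Hence the three sides have constant leading terms, and the inner leading terms have the form (\ref{eq_shape}). Their potential is $U^\circ\ne0$, so we are in case (a) of Lemma~\ref{lem_three}. Lemma~\ref{lem_rigid}, with $q=\Psi'/\Psi$, shows that the point is split.
\end{proof}

\begin{proof}[Proof of the proposition]
Choose a curve in $V$ on which $r_*$ is not constant. Expanding at a pole of $r_*$ gives a point with $|r_*|>1$. For any point let
$$B=\max\Big(1,\ \max_{\Delta}\ \min_{g\subset\Delta}|r_g|^{-3}\Big),$$
where $\Delta$ ranges over the four triples of bodies. Among the vectors of $\T$ with $\log|r_*|\ge1$, minimize $B$ and then $a$. Increasing the distances increases neither quantity. So by Lemmas~\ref{lem_settle} and \ref{lem_triple} we are done, unless the minimizer is settled with $a>1$. Its shortest pairs are then two disjoint pairs or a triangle, and $r_*$ is a cross distance.

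Suppose they are two disjoint pairs. Every triple contains a long pair, so $B=1$, and this persists after a move. By Lemma~\ref{lem_two} we can let $\bar r_*\to\infty$ without changing $a$. Rescaling the new exponent vector to $\log|r_*|=1$ lowers $a$, a contradiction.

Suppose they form a triangle. Then $B=a=|r_*|^{2\theta}$ for some rational $\theta>0$. Since $\T$ is a cone, minimality gives $B\ge|r_*|^{2\theta}$ at every point with $|r_*|>1$. Apply this after an arbitrary move. For each side $g$ of the triangle we get $|\bar r_g|_v^3\,|\bar r_*|_v^{2\theta}\le1$ for every $v$. Hence each $\bar r_g^3\bar r_*^{2\theta}$ is constant.

The inner leading terms therefore have the form (\ref{eq_shape}). Their potential is zero, because $a>1$. By Lemma~\ref{lem_three}, the eigenvalues $\lambda,\lambda'$ are nonzero and have transcendental quotient.

Since $\|\xi_0\eta_0\|\le1<R^2$, we may assume $\|\eta_0\|<|w|$. Then the inner $w_g$ have size $|w|$, and the inner $z_g$ have size less than $|z|$. So $\bar r_*^2\propto\bar\xi_0\Psi$, with $\bar\xi_0$ linear. The relation just found says that
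$$h=(\Phi\Psi)^{-3/2}\propto(\bar\xi_0\Psi)^\theta.$$
Put $p=\Phi'/\Phi$, $q=\Psi'/\Psi$, $\ell=\bar\xi_0'/\bar\xi_0$ and $k=1+\frac23\theta$. Then
$$p=-kq-(k-1)\ell,\qquad p'+p^2=-\lambda h,\qquad q'+q^2=-\lambda'h,\qquad \ell'=-\ell^2.$$
Differentiating the first equation gives
$$H:=p^2+kq^2+(k-1)\ell^2=-(\lambda+k\lambda')h\ne0.$$
Thus $q'=-q^2+cH$, where $c=\lambda'/(\lambda+k\lambda')$ is transcendental.

The equation $H'=\theta(q+\ell)H$ is now a homogeneous cubic equation in $q$ and $\ell$. The coefficient of $q^3$ is
$$(k+k^2)\big(2c(k+k^2)-2-\theta\big)\ne0.$$
Since $H\ne0$, it follows that $\ell\ne0$ and that $q/\ell$ is constant. Then $h\propto\ell^2$, so $\theta(q+\ell)=-2\ell$. Hence $q=\beta\ell$ and $p=\alpha\ell$ with $\alpha,\beta$ rational. But then
$$\frac{\lambda}{\lambda'}=\frac{\alpha(\alpha-1)}{\beta(\beta-1)}$$
is rational. This contradiction proves the proposition, and with it Theorem~\ref{th_main}.
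\end{proof}

\end{document}
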